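\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\begin{document}
\title[Eigenvalues of Brownian motion on $GL(N;\mathbb{C})$]{The joint eigenvalue density and large deviations for Brownian motion on $GL(N;\mathbb{C})$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{60B20, 60F10, 46L54, 58J65}
\keywords{Matrix Brownian motion, heat kernel, Coulomb gas, large deviations, Brown measure, free multiplicative Brownian motion}

\begin{abstract}
We compute the joint density of the eigenvalues of Brownian motion on $GL(N;\mathbb{C})$, for every $N$, every invertible initial matrix, and every nondegenerate elliptic covariance. For a unitary initial matrix, the density is the product of a squared Vandermonde determinant, a Gaussian in the logarithms of the moduli, and a heat kernel on $U(N)$ for a metric stretched in the diagonal directions.

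We give two applications, both for unitary initial matrices. First, an explicit Markov kernel turns these eigenvalues into those of unitary Brownian motion, exactly and for each $N$. Second, the empirical eigenvalue distribution satisfies a large deviation principle at speed $N^{2}$. The unique zero of the rate function is the Brown measure of the corresponding free multiplicative Brownian motion.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In this paper, we find the joint law of the eigenvalues of Brownian motion on $GL(N;\mathbb{C})$ (Theorem \ref{main.thm}). For the standard Brownian motion at time $t$, started at the identity, the density with respect to Lebesgue measure on $\mathbb{C}^{N}$ is a constant times
\begin{equation}
\prod_{j<k}|\lambda_{j}-\lambda_{k}|^{2}\;\prod_{j=1}^{N}\frac{e^{-\frac{N}{t}\log^{2}|\lambda_{j}|}}{|\lambda_{j}|^{N+1}}\;\;p_{t,t/2}\left(\operatorname{diag}\left(\frac{\lambda_{1}}{|\lambda_{1}|},\ldots,\frac{\lambda_{N}}{|\lambda_{N}|}\right)\right).\label{intro}
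\end{equation}
Here $p_{t,t/2}$ is the heat kernel on $U(N)$ for a driving noise of variance $t/N$ off the diagonal and $t/(2N)$ on the diagonal. This is the multiplicative counterpart of Ginibre's formula \cite{Ginibre}. We use it to prove (1) an exact, finite-$N$ form of the model deformation phenomenon and (2) a large deviation principle for the eigenvalues.

We first recall the history of the problem. The heat kernel measures on $U(N)$ and $GL(N;\mathbb{C})$ are linked by the Segal--Bargmann transform of Hall \cite{Hall1}, which grew out of work of Gross \cite{Gross}. Biane \cite{BianeFields,BianeJFA} studied this link for large $N$ and introduced the free unitary Brownian motion $u_{t}$ and the free multiplicative Brownian motion $b_{t}$. After work of Hall and Kemp \cite{HK} on its support, the Brown measure of $b_{t}$ was computed by Driver, Hall, and Kemp \cite{DHK}. The answer has two unexpected features. In polar coordinates, the density on the support is a function of the angle divided by $r^{2}$. Moreover, a map that is constant along radial segments pushes the Brown measure forward to the law of $u_{t}$.

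Ho and Zhong \cite{HZ} added a unitary initial condition $u$. Hall and Ho \cite{HallHo2} added a complex covariance parameter $\gamma$ and showed that changing $\gamma$ pushes the Brown measure of $ub_{t,\gamma}$ forward under an explicit map. This is the model deformation phenomenon. In \cite{HallHoSpec}, they proved that the support of this measure is the whole spectrum of $ub_{t,\gamma}$. On the matrix side, Brailovskaya, Cook, Kemp, and Parraud \cite{BCKP} proved that the eigenvalues converge to the Brown measure, which settled a conjecture of Biane.

These results describe the limit. At finite $N$, there is the identity of Hall and Ho \cite{HallHoHeat} for second moments of characteristic polynomials, but we know of no earlier formula for the joint law of the eigenvalues and no earlier large deviation principle for them.

We now summarize our applications, in which the initial matrix is unitary. Theorem \ref{coupling.thm} constructs the eigenvalues of unitary Brownian motion from the arguments of the eigenvalues in $GL(N;\mathbb{C})$, by a random rule that does not depend on the initial matrix. Together with (\ref{intro}), it shows that both features found in \cite{DHK} have exact counterparts at each $N$. Theorem \ref{ldp.thm} is the large deviation principle. It is the analog of the theorems of Ben Arous--Zeitouni \cite{BZ} and Hiai--Petz \cite{HP} for Ginibre matrices. Theorem \ref{zero.thm} characterizes the Brown measure of $ub_{t,\gamma}$ as the unique minimizer of the rate function. In particular, a macroscopic deviation from the Brown measure has probability at most $e^{-cN^{2}}$.

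The proof of the density formula combines two classical decompositions. One is the Schur decomposition, as used for the Ginibre ensemble \cite[Chapter 6]{HKPV} and, by Kieburg and K\"{o}sters \cite{KK}, for ensembles invariant under left and right multiplication by unitaries. Our ensembles lack that invariance, which is why the last factor in (\ref{intro}) appears. The other is the Iwasawa decomposition of a Brownian motion, familiar from the theory of Lyapunov exponents \cite{NRW,Liao}.

The main difficulty in the large deviation principle is the asymptotics of that last factor. It is obtained from the usual heat kernel of $U(N)$ by running a heat equation on the diagonal torus \emph{backward}. A backward flow cannot in general be followed on the exponential scale. We show that here it can, because the gradient of the logarithm of the heat kernel is asymptotically equicontinuous (Proposition \ref{grad.prop}).

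\section{A general formula for the eigenvalue density}

\subsection{The Brownian motions}

Fix $t>0$ and $\gamma\in\mathbb{C}$ with $|\gamma|\leq t$. Let $W(r)$, $0\leq r\leq1$, be the Brownian motion in $N\times N$ matrices with
\begin{equation}
dW_{jk}\,d\overline{W}_{lm}=\frac{t}{N}\delta_{jl}\delta_{km}\,dr,\qquad dW_{jk}\,dW_{lm}=\frac{\gamma}{N}\delta_{jm}\delta_{kl}\,dr.\label{cov}
\end{equation}
Its law is invariant under unitary conjugation. Let $B_{t,\gamma}$ be the value at $r=1$ of the solution of
\[
dB=B\circ i\,dW=B\left(i\,dW-\frac{\gamma}{2}\,dr\right),\qquad B(0)=I,
\]
where $\circ$ denotes the Stratonovich differential. The case $\gamma=0$ is the standard Brownian motion on $GL(N;\mathbb{C})$, and $U_{t}:=B_{t,t}$ is the unitary Brownian motion. Replacing $W$ by its free counterpart gives the element $b_{t,\gamma}$ of \cite{HallHoSpec}.

From now on, $|\gamma|<t$. The diffusion is then elliptic, so $B_{t,\gamma}$ has a density. We write $\tau=t-\gamma=\tau_{1}+i\tau_{2}$ and set
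\begin{equation}
\kappa=\frac{\tau_{2}}{\tau_{1}},\qquad\sigma=\frac{|\tau|^{2}}{2\tau_{1}},\qquad s=t-\sigma=\frac{t^{2}-|\gamma|^{2}}{2\tau_{1}}.\label{param}
\end{equation}
Then $0<s<t$. When $\gamma=0$, we have $\tau_{1}=t$, $\kappa=0$, and $s=\sigma=t/2$.

We identify vectors with diagonal matrices, and we write
\[
\Gamma_{c}(z)=\left(\frac{N}{2\pi c}\right)^{N/2}e^{-N|z|^{2}/(2c)},\qquad z\in\mathbb{R}^{N},\quad c>0.
\]
Let $\varrho_{j}=(N+1-2j)/2$, so that $|\varrho|^{2}=N(N^{2}-1)/12$. The \textbf{Weyl denominator} is
\begin{equation}
D(w)=\prod_{j<k}2\sinh\frac{w_{j}-w_{k}}{2}=\sum_{\omega\in S_{N}}\operatorname{sgn}(\omega)\,e^{\omega(\varrho)\cdot w}.\label{Ddef}
\end{equation}
If $\lambda_{j}=e^{w_{j}}$, then $|D(w)|^{2}=\prod_{j<k}|\lambda_{j}-\lambda_{k}|^{2}\prod_{j}|\lambda_{j}|^{1-N}$.

For $0<c\leq t$, let $H$ be a Hermitian Brownian motion whose entries on and above the diagonal are independent. The off-diagonal entries are complex Brownian motions of variance $t/N$, and the diagonal ones have variance $c/N$. Let $V_{t,c}$ be the value at time $1$ of the solution of $dV=V\circ i\,dH$ with $V(0)=I$. The \textbf{deformed heat kernel} $p_{t,c}$ is the density of $V_{t,c}$ with respect to the Haar probability measure on $U(N)$. It is smooth and positive, and $V_{t,t}$ has the law of $U_{t}$.

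The generator of $V$ is the generator of unitary Brownian motion minus $(t-c)/(2N)$ times the left-invariant Laplacian in the diagonal directions. The first operator is bi-invariant, so the two commute. Hence
\begin{equation}
V_{t,c}\overset{d}{=}V_{t,c'}\,e^{i\xi},\qquad0<c'<c\leq t,\label{Vconv}
\end{equation}
where $\xi$ is independent of $V_{t,c'}$ and has density $\Gamma_{c-c'}$.

\subsection{The main result}

Each $X\in GL(N;\mathbb{C})$ has a unique \textbf{Iwasawa decomposition} $X=qe^{a}n$. Here $q=q(X)$ is unitary, $a=a(X)$ is in $\mathbb{R}^{N}$, and $n$ is upper triangular with ones on the diagonal. We list eigenvalues in uniformly random order and write them as
\[
\lambda_{j}=e^{w_{j}},\qquad w=v+i\theta,\qquad v\in\mathbb{R}^{N},\quad\theta\in(\mathbb{R}/2\pi\mathbb{Z})^{N}.
\]

\begin{theorem}
\label{main.thm}Let $|\gamma|<t$ and $A\in GL(N;\mathbb{C})$. For $k\in U(N)$, put $q_{k}=q(k^{\ast}Ak)$ and $a_{k}=a(k^{\ast}Ak)$. The eigenvalues of $AB_{t,\gamma}$ have the following density with respect to $dv\,d\theta$:
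\begin{equation}
C_{N}|D(w)|^{2}\int_{U(N)}e^{-\frac{N}{\tau_{1}}|v-a_{k}|^{2}-2\varrho\cdot a_{k}}\,p_{t,s}\left(q_{k}^{-1}e^{i(\theta-\kappa v+\kappa a_{k})}\right)dk,\label{general}
\end{equation}
where
\[
C_{N}=\frac{1}{N!\,(2\pi)^{N}}\left(\frac{N}{\pi\tau_{1}}\right)^{N/2}e^{-\tau_{1}(N^{2}-1)/12}.
\]
In particular, if $A$ is unitary, the density is
\begin{equation}
C_{N}\,|D(w)|^{2}\,e^{-N|v|^{2}/\tau_{1}}\,g(\theta-\kappa v),\qquad g(\delta):=\int_{U(N)}p_{t,s}(k^{\ast}A^{-1}k\,e^{i\delta})\,dk.\label{unitaryCase}
\end{equation}
\end{theorem}

We call $g$ the \textbf{angular factor}. Taking $A=I$ and $\gamma=0$ gives (\ref{intro}).

\begin{remark}
The Peter--Weyl theorem expresses $g$ as a series. Let $\pi$ run over the highest weights of $U(N)$. Let $\chi_{\pi}$ be the character and $K_{\pi\ell}$ the multiplicity of the weight $\ell$, which is a Kostka number. Then
\[
g(\delta)=\sum_{\pi}e^{-\frac{t}{2N}(|\pi+\varrho|^{2}-|\varrho|^{2})}\chi_{\pi}(A)\sum_{\ell\in\mathbb{Z}^{N}}K_{\pi\ell}\,e^{\frac{\sigma}{2N}|\ell|^{2}-i\ell\cdot\delta}.
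\]
The series converges because $|\ell|\leq|\pi|$ whenever $K_{\pi\ell}\neq0$, and $\sigma<t$. The inequality $\sigma<t$ is equivalent to $|\gamma|<t$.
\end{remark}

The theorem rests on two lemmas, which we prove at the end of this subsection.

\begin{lemma}
\label{schur.lem}Let $X$ be a random element of $GL(N;\mathbb{C})$ that has a density. Suppose that, for each $k\in U(N)$, the pair $(q(k^{\ast}Xk),a(k^{\ast}Xk))$ has a density $\varphi_{k}(q,a)$ with respect to $dq\,da$, and that $\varphi_{k}(q,a)$ is continuous in $(k,q,a)$. Then the eigenvalues of $X$ have density
\[
c_{N}\,|D(w)|^{2}\,e^{-2\varrho\cdot v}\int_{U(N)}\varphi_{k}(e^{i\theta},v)\,dk,
\]
where $c_{N}$ depends only on $N$.
\end{lemma}

\begin{lemma}
\label{qr.lem}For $X_{0}\in GL(N;\mathbb{C})$, we have
\[
\big(q(B_{t,\gamma}X_{0}),\,a(B_{t,\gamma}X_{0})\big)\overset{d}{=}\big(q(X_{0})\,V_{t,s}\,e^{i\kappa\xi},\;a(X_{0})+\xi\big),
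\]
where $\xi$ is independent of $V_{t,s}$ and has density $\Gamma_{\tau_{1}/2}(\xi-\tau_{1}\varrho/N)$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main.thm}]
The matrix $X=B_{t,\gamma}A$ has the same eigenvalues as $AB_{t,\gamma}$, and $k^{\ast}Xk$ has the law of $B_{t,\gamma}k^{\ast}Ak$. By Lemma \ref{qr.lem},
\[
\varphi_{k}(q,a)=\Gamma_{\tau_{1}/2}\left(a-a_{k}-\frac{\tau_{1}\varrho}{N}\right)p_{t,s}\left(q_{k}^{-1}qe^{-i\kappa(a-a_{k})}\right),
\]
which is continuous. We insert this into Lemma \ref{schur.lem} and expand the square in the Gaussian. The terms $\pm2\varrho\cdot v$ cancel, and we get (\ref{general}) with $c_{N}$ in place of $1/(N!(2\pi)^{N})$. For unitary $A$, we have $q_{k}=k^{\ast}Ak$ and $a_{k}=0$, which gives (\ref{unitaryCase}).

To find $c_{N}$, average (\ref{unitaryCase}) over a Haar-distributed $A$. This replaces $g$ by $1$. By (\ref{Ddef}),
\[
\int|D(w)|^{2}e^{-N|v|^{2}/\tau_{1}}\,dv\,d\theta=N!\,(2\pi)^{N}\left(\frac{\pi\tau_{1}}{N}\right)^{N/2}e^{\tau_{1}|\varrho|^{2}/N},
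\]
so $c_{N}=1/(N!(2\pi)^{N})$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{schur.lem}]
The Haar measure of $GL(N;\mathbb{C})$ is $|\det X|^{-2N}$ times Lebesgue measure. In Iwasawa coordinates, it is a constant times $e^{4\varrho\cdot a}\,dq\,da\,dn$.

In Schur coordinates $X=k(\Lambda+T)k^{\ast}$, with $\Lambda$ diagonal and $T$ strictly upper triangular, Lebesgue measure is a constant times $\prod_{j<l}|\lambda_{j}-\lambda_{l}|^{2}\,d\Lambda\,dT\,dk$. See \cite[Section 6.3]{HKPV}. We substitute $\Lambda+T=e^{w}n$, which has Jacobian $\prod_{j}e^{2(N-j+1)v_{j}}$. Thus, if $F$ is a Borel density with respect to Haar measure, the corresponding eigenvalue density is a constant times
\begin{equation}
|D(w)|^{2}e^{2\varrho\cdot v}\int\!\!\int F(ke^{i\theta}e^{v}nk^{\ast})\,dn\,dk.\label{schur}
\end{equation}
On the other hand, if $F$ is the density of $X$, then for each $k$ and almost every $(q,a)$,
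\begin{equation}
\varphi_{k}(q,a)=\mathrm{const}\cdot e^{4\varrho\cdot a}\int F(kqe^{a}nk^{\ast})\,dn.\label{iwasawa}
\end{equation}

Since the diagonal unitaries form a null set when $N\geq2$, we smooth before combining these formulas. Let $U$ be an independent unitary matrix with a continuous density $\chi$. Then $UX$ has density $\int\chi(u)F(u^{-1}\,\cdot\,)\,du$. Apply (\ref{schur}) to this function, and use Tonelli's theorem and (\ref{iwasawa}). We find that the eigenvalues of $UX$ have density
\[
c_{N}|D(w)|^{2}e^{-2\varrho\cdot v}\int\!\!\int\chi(ke^{i\theta}q^{-1}k^{\ast})\,\varphi_{k}(q,v)\,dq\,dk.
\]
Now let $\chi$ concentrate at the identity. The eigenvalue law of $UX$ converges weakly to that of $X$, and the last expression converges locally uniformly to the claimed density.
\end{proof}

\begin{proof}[Proof of Lemma \ref{qr.lem}]
Reversing the order of the increments does not change the law at time $1$. Hence $B_{t,\gamma}X_{0}$ has the law of $X(1)$, where $dX=(\circ\,i\,dW)X$ and $X(0)=X_{0}$. Write $X=qR$ with $R=e^{a}n$. Then
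\begin{equation}
q^{-1}\circ dq+(\circ\,dR)R^{-1}=q^{-1}(\circ\,i\,dW)q.\label{split}
\end{equation}
Define $Z$ by the It\^{o} integral $dZ=q^{-1}(i\,dW)q$. By unitary invariance and L\'{e}vy's theorem, $Z$ has the law of $iW$.

The first term in (\ref{split}) is skew-Hermitian, and the second is upper triangular with real diagonal $da$. Thus, the martingale part of $q^{-1}dq$ is
\[
dY=dZ_{-}-dZ_{-}^{\ast}+i\operatorname{Im}dZ_{0},
\]
where $Z_{-}$ and $Z_{0}$ are the strictly lower triangular and diagonal parts of $Z$. The right-hand side of (\ref{split}) equals $dZ+\frac{1}{2}(dZ\,dY-dY\,dZ)$. By (\ref{cov}), the correction term is diagonal. In the $(j,j)$ entry of $dZ\,dY-dY\,dZ$, each index $k>j$ contributes $(t-\gamma)\,dr/N$, and each index $k<j$ contributes the negative of this. The correction is therefore $(\tau\varrho/N)\,dr$. With $\zeta(r)=Z_{0}(r)+r\tau\varrho/N$, we obtain
\[
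da=\operatorname{Re}d\zeta,\qquad q^{-1}\circ dq=dZ_{-}-dZ_{-}^{\ast}+i\operatorname{Im}d\zeta.
\]

The coordinates of $\zeta$ are independent of one another and of $Z_{-}$. Their real and imaginary parts have variances $\tau_{1}/(2N)$ and $(2t-\tau_{1})/(2N)$, and covariance $\tau_{2}/(2N)$. It follows that $\eta=\operatorname{Im}\zeta-\kappa\operatorname{Re}\zeta$ is a Brownian motion with no drift and variance $s/N$, independent of $\xi:=\operatorname{Re}\zeta$.

Finally, put $V=q(X_{0})^{-1}qe^{-i\kappa\xi}$. Then
\[
V^{-1}\circ dV=e^{i\kappa\xi}(dZ_{-}-dZ_{-}^{\ast})e^{-i\kappa\xi}+i\,d\eta.
\]
Given the path of $\xi$, the conjugation only multiplies the increments of $Z_{-}$ by deterministic phases. Hence $V(1)$ has the law of $V_{t,s}$ and is independent of $\xi(1)$.
\end{proof}

\section{Applications}

In the rest of the paper, the initial matrix is unitary. We define the \textbf{twisted angle} of $\lambda\in\mathbb{C}^{\ast}=\mathbb{C}\setminus\{0\}$ by
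\[
\delta(\lambda)=\arg\lambda-\kappa\log|\lambda|\in\mathbb{R}/2\pi\mathbb{Z}.
\]
It is the ordinary argument when $\gamma$ is real. Its level sets are the spirals that appear in \cite{HallHo2}.

\subsection{Model deformation for finite $N$}

\begin{theorem}
\label{coupling.thm}Let $A$ be unitary, and let $\delta=\theta-\kappa v$ be the vector of twisted angles of the eigenvalues of $AB_{t,\gamma}$.
\begin{enumerate}
\item Given $\delta$, the vector $v$ has density proportional to
\[
|D(\tau v/\tau_{1}+i\delta)|^{2}\,e^{-N|v|^{2}/\tau_{1}}.
\]
\item Given $\delta$, choose $\phi\in\mathbb{R}^{N}$ with density proportional to
\[
\prod_{j<k}|e^{i\phi_{j}}-e^{i\phi_{k}}|^{2}\;e^{-N|\phi-\delta|^{2}/(2\sigma)},
\]
using any real representatives of the $\delta_{j}$. Then $(e^{i\phi_{1}},\ldots,e^{i\phi_{N}})$ has exactly the law of the eigenvalues of $AU_{t}$.
\end{enumerate}
Both conditional laws depend only on $N$ and $\tau$.
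\end{theorem}

\begin{proof}
Since $w=\tau v/\tau_{1}+i\delta$, the first point is immediate from (\ref{unitaryCase}).

For the second, expand $|D(w)|^{2}$ by (\ref{Ddef}) into terms $\pm e^{a\cdot w+b\cdot\bar{w}}$, where $a$ and $b$ are permutations of $\varrho$. We have
\begin{align*}
\int e^{a\cdot w+b\cdot\bar{w}}\,\Gamma_{\tau_{1}/2}(v)\,dv&=e^{i(a-b)\cdot\delta}\exp\left\{\frac{(\tau a+\bar{\tau}b)\cdot(\tau a+\bar{\tau}b)}{4N\tau_{1}}\right\}\\
&=e^{\tau_{1}|\varrho|^{2}/N}\,e^{i(a-b)\cdot\delta}\,e^{-\sigma|a-b|^{2}/(2N)}.
\end{align*}
The last factor is the Fourier multiplier for convolution with $\Gamma_{\sigma}$. Summing the terms gives
\begin{equation}
C_{N}\int|D(w)|^{2}e^{-N|v|^{2}/\tau_{1}}\,dv=\frac{1}{N!\,(2\pi)^{N}}\int_{\mathbb{R}^{N}}|D(i\phi)|^{2}\,\Gamma_{\sigma}(\delta-\phi)\,d\phi.\label{marginal}
\end{equation}
Thus, $(\delta,\phi)$ has joint density $g(\delta)\Gamma_{\sigma}(\delta-\phi)|D(i\phi)|^{2}/(N!(2\pi)^{N})$. The density of $\phi$ modulo $2\pi$ is then $|D(i\phi)|^{2}(g\ast\Gamma_{\sigma})(\phi)/(N!(2\pi)^{N})$. By (\ref{Vconv}),
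\[
(g\ast\Gamma_{\sigma})(\phi)=\int_{U(N)}p_{t,t}(k^{\ast}A^{-1}k\,e^{i\phi})\,dk.
\]
This is the density of $k^{\ast}Ak\,U_{t}$ at $e^{i\phi}$, with $k$ Haar distributed. The Weyl integration formula completes the proof.
\end{proof}

\subsection{Large deviations}

We need some notation to write down the rate function. Let $\mathcal{H}=L^{2}(0,1)$, with norm $\Vert\cdot\Vert$, and let $\bar{x}$ denote the mean of $x\in\mathcal{H}$. Let $\mathcal{X}\subset\mathcal{H}$ be the closed convex set of nondecreasing functions with $x(1^{-})-x(0^{+})\leq2\pi$. By Helly's theorem, the sets $\{x\in\mathcal{X}:|\bar{x}|\leq R\}$ are compact.

We call $x\in\mathcal{X}$ a \textbf{lift} of a probability measure $\nu$ on $\mathbb{R}/2\pi\mathbb{Z}$ if $x$ pushes Lebesgue measure forward to $\nu$. If we extend a lift by $x(a+1)=x(a)+2\pi$, the other lifts are its translates in the variable $a$. Thus, $\nu$ has exactly one lift with any given mean.

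The \textbf{logarithmic energy} of $x\in\mathcal{X}$ is
\[
E(x)=-\frac{1}{2}\int_{0}^{1}\!\!\int_{0}^{1}\log|e^{ix(a)}-e^{ix(b)}|\,da\,db\in[0,\infty],
\]
and we set $E=\infty$ outside $\mathcal{X}$. Since $-\log\sin(z/2)$ is convex on $(0,2\pi)$, the function $E$ is convex. It is also lower semicontinuous, and it is finite on a dense subset of $\mathcal{X}$ (Lemma \ref{gamma.lem}). We write $\partial E$ for its subdifferential.

Fix a probability measure $\nu_{0}$ on the circle and a lift $x_{0}$ of $\nu_{0}$. For each $h\in L^{2}([0,t];\mathcal{H})$, the equation
\begin{equation}
\dot{y}(r)+\partial E(y(r))\ni h(r),\qquad y(0)=x_{0},\label{flow}
\end{equation}
has a unique solution $y^{h}$ \cite[Theorems 3.4 and 3.6]{Brezis}. For $x\in\mathcal{X}$, define
\begin{align}
J(x)&=\inf\left\{\frac{1}{2}\int_{0}^{t}\Vert h(r)\Vert^{2}\,dr:\;y^{h}(t)=x\right\},\nonumber\\
\Phi^{\sigma}(x)&=\sup_{y:\,E(y)<\infty}\left\{J(y)-2E(y)-\frac{\Vert x-y\Vert^{2}}{2\sigma}\right\}.\label{PhiSigma}
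\end{align}
The function $J$ is the action for Dyson's Brownian motion on the circle. Finally, set
\[
\Theta(\nu)=\inf\{\Phi^{\sigma}(x):x\text{ is a lift of }\nu\}.
\]

\begin{theorem}
\label{ldp.thm}Let $|\gamma|<t$. Let $A_{N}\in U(N)$ be deterministic matrices whose empirical eigenangle distributions converge weakly to $\nu_{0}$. Let $\mu_{N}$ be the empirical eigenvalue distribution of $A_{N}B_{t,\gamma}$. Then $\mu_{N}$ satisfies a large deviation principle at speed $N^{2}$, in the space of probability measures on $\mathbb{C}^{\ast}$ with the weak topology. The good rate function is
\[
I(\mu)=I_{0}(\mu)+\Theta(\delta_{\ast}\mu),
\]
where $\Theta$ is bounded and continuous and
\[
I_{0}(\mu)=-\iint\log|\lambda-\lambda'|\,d\mu(\lambda)\,d\mu(\lambda')+\int\left(\frac{\log^{2}|\lambda|}{\tau_{1}}+\log|\lambda|\right)d\mu(\lambda)+\frac{\tau_{1}}{12}.
\]
Here $I_{0}(\mu)=\infty$ if $\log^{2}|\lambda|$ is not $\mu$-integrable.
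\end{theorem}

The case $A_{N}=I$ corresponds to $x_{0}=0$. The proof shows that $\Theta$ does not depend on the choice of the lift $x_{0}$.

\begin{theorem}
\label{zero.thm}Let $u$ be a unitary element, freely independent of $b_{t,\gamma}$, whose argument has law $\nu_{0}$. The function $I$ vanishes at exactly one measure, the Brown measure of $ub_{t,\gamma}$. Consequently, for each neighborhood $O$ of this measure, there is $c>0$ such that
\[
\mathbb{P}(\mu_{N}\notin O)\leq e^{-cN^{2}}
\]
for all large $N$. Furthermore, let $y=y^{0}(t)$ be the solution of (\ref{flow}) with $h=0$. Then $\partial E(y)$ is a single point, and $y+2\sigma\,\partial E(y)$ is a lift of the law of the twisted angle under the Brown measure.
\end{theorem}

We prove these results in Section \ref{proofs.sec}. Only the identification of the unique zero with the Brown measure uses \cite{BCKP}.

\begin{remark}
Theorem \ref{main.thm} allows any invertible $A$, but we prove the large deviation principle only for unitary $A$. We also do not treat the degenerate covariances $|\gamma|=t$, except for the unitary case $\gamma=t$ that enters the proof.
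\end{remark}

\section{Asymptotics of the angular factor}

The purpose of this section is to prove the following result, in the setting of Theorem \ref{ldp.thm}.

\begin{theorem}
\label{angular.thm}The infimum defining $\Theta$ is attained, and $\Theta$ is continuous. Moreover, uniformly in $\delta\in(\mathbb{R}/2\pi\mathbb{Z})^{N}$,
\[
-\frac{1}{N^{2}}\log g(\delta)=\Theta\left(\frac{1}{N}\sum_{j=1}^{N}\text{point mass at }\delta_{j}\right)+o(1).
\]
\end{theorem}

\subsection{Passing to the universal cover}

We identify $\mathbb{R}^{N}$ with the step functions in $\mathcal{H}$, so that $\Vert x\Vert^{2}=|x|^{2}/N$. The symbol $\nabla$ denotes the gradient for this norm. Constants $C$ do not depend on $N$. The \textbf{alcove} is the convex set
\[
\mathcal{C}_{N}=\{x\in\mathbb{R}^{N}:x_{1}<\cdots<x_{N}<x_{1}+2\pi\},
\]
whose closure is $\mathcal{X}\cap\mathbb{R}^{N}$. We put $E_{N}(x)=-N^{-2}\log|D(ix)|$ on $\mathcal{C}_{N}$ and $E_{N}=\infty$ elsewhere. This function is convex and is at least $-\log2$.

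Let $\mathcal{W}$ be the group generated by the reflections in the hyperplanes $x_{j}-x_{k}\in2\pi\mathbb{Z}$. It consists of the permutations composed with the translations by $2\pi n$, where $n\in\mathbb{Z}^{N}$ and $\sum n_{j}=0$. The orbit of any $y$ meets $\overline{\mathcal{C}}_{N}$ in a single point $\hat{y}$. As for any reflection group,
\begin{equation}
\Vert x-\hat{y}\Vert\leq\Vert x-y\Vert,\qquad x\in\overline{\mathcal{C}}_{N}.\label{fold}
\end{equation}

The shift $Sx=(x_{2},\ldots,x_{N},x_{1}+2\pi)$ preserves $\overline{\mathcal{C}}_{N}$ and the empirical measure of $x$ modulo $2\pi$. It raises the mean by $2\pi/N$. By compactness and the uniqueness of lifts, we obtain the following fact:
\begin{equation}
\begin{array}{l}
\text{if the empirical measures of }x^{N}\in\overline{\mathcal{C}}_{N}\text{ converge to }\nu,\\
\text{then each lift of }\nu\text{ is the limit of a sequence }S^{n_{N}}x^{N}.
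\end{array}\label{lifts}
\end{equation}
In particular, we can choose the eigenangles $\alpha=\alpha^{N}\in\overline{\mathcal{C}}_{N}$ of $A_{N}$ so that $\alpha\rightarrow x_{0}$.

The universal cover of $U(N)$ is $SU(N)\times\mathbb{R}$. For $x\in\mathbb{R}^{N}$, we regard $e^{ix}$ as the point $(e^{i(x-\bar{x})},\bar{x})$ of the cover. Let $\tilde{p}_{t,c}$ be the density of the lift of $V_{t,c}$, with Haar measure normalized to agree locally with that of $U(N)$. For $0<c\leq t$, define
\[
G_{c}(x)=\int_{U(N)}\tilde{p}_{t,c}(k^{\ast}e^{-i\alpha}k\,e^{ix})\,dk,\qquad f_{c}=-\frac{1}{N^{2}}\log G_{c}.
\]
The function $G_{c}$ is smooth and positive. It is $\mathcal{W}$-invariant, since the noise defining $V_{t,c}$ is invariant under conjugation by permutation matrices. Summing over the fibers of the covering, and using the lifted form of (\ref{Vconv}), we get
\begin{equation}
g(x)=\sum_{n\in\mathbb{Z}}G_{s}(S^{n}x),\qquad G_{c}=G_{c'}\ast\Gamma_{c-c'}\quad(0<c'<c\leq t).\label{Gconv}
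\end{equation}
The trace of the noise is independent of its traceless part, so
\begin{equation}
f_{c}(x)=\frac{(\bar{x}-\bar{\alpha})^{2}}{2c}+f_{c}^{0}(x),\label{f0}
\end{equation}
where $f_{c}^{0}$ depends only on $x-\bar{x}$.

For fixed $N$, the function $f_{c}^{0}$ depends continuously on $\alpha$, uniformly in $x$. We may therefore move $\alpha$ into the open alcove, keeping $\bar{\alpha}$ fixed, while changing $f_{s}$ by at most $1/N$. We assume from now on that $\alpha\in\mathcal{C}_{N}$.

\begin{lemma}
\label{basic.lem}Let $0<c\leq t$ and $m=-\nabla f_{c}$.
\begin{enumerate}
\item The function $f_{c}(x)-\Vert x\Vert^{2}/(2c)$ is concave.
\item If $d\geq0$ and $d\equiv x_{j}-x_{k}$ modulo $2\pi$, then $m_{j}(x)-m_{k}(x)\geq-d/c$.
\item Each coordinate of $\nabla f_{c}^{0}$ is bounded by $2\pi/c$, and the oscillation of $f_{c}^{0}$ is at most $C/c$. Moreover, $|f_{t}^{0}|\leq C$.
\end{enumerate}
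\end{lemma}

\begin{proof}
By (\ref{Gconv}), the function $G_{c}(x)e^{N|x|^{2}/(2(c-c'))}$ is the Laplace transform of a positive measure and hence is log-convex. Letting $c'\rightarrow0$ proves Point 1.

Let $x'$ be obtained from $x$ by decreasing $x_{j}$ by $d$ and increasing $x_{k}$ by $d$. Then $x'$ is the image of $x$ under a reflection in $\mathcal{W}$, so $m(x')$ is $m(x)$ with its $j$th and $k$th entries exchanged. Point 1 gives $(m(x)-m(x'))\cdot(x-x')\geq-|x-x'|^{2}/c$. This is Point 2 when $d>0$. When $d=0$, symmetry gives $m_{j}=m_{k}$.

Point 2 shows that $|m_{j}-m_{k}|\leq2\pi/c$, which bounds $\nabla f_{c}^{0}=\bar{m}-m$. The oscillation bound follows by restricting to the alcove. Finally, $\sqrt{t/(2\pi)}\,e^{-N^{2}f_{t}^{0}}$ is a conjugation-invariant probability density on $SU(N)$, evaluated on the diagonal. It therefore takes the value $1$ somewhere, and the bound on $f_{t}^{0}$ follows.
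\end{proof}

When $c=t$, we can say more. The lifted eigenangles of unitary Brownian motion started at $e^{i\alpha}$ form \textbf{Dyson's Brownian motion}
\begin{equation}
dx=-\nabla E_{N}(x)\,dr+N^{-1/2}d\beta,\qquad x(0)=\alpha,\label{dyson}
\end{equation}
where $\beta$ is a standard Brownian motion in $\mathbb{R}^{N}$. The equation has a unique strong solution, which stays in $\mathcal{C}_{N}$ \cite{Dyson,CL}. By the Weyl integration formula, $x(t)$ has density
\begin{equation}
(2\pi)^{-N}|D(ix)|^{2}G_{t}(x)=(2\pi)^{-N}e^{-N^{2}(2E_{N}(x)+f_{t}(x))}.\label{dysonDensity}
\end{equation}
The process is also the Doob transform, by $|D(ix)|$, of the Brownian motion $\alpha+N^{-1/2}\beta$ killed on leaving $\mathcal{C}_{N}$; see \cite{HW}. If $Z_{t}(\alpha,x)$ is the transition density of the killed process, then
\begin{equation}
G_{t}(x)=(2\pi)^{N}e^{t|\varrho|^{2}/(2N)}\frac{Z_{t}(\alpha,x)}{|D(i\alpha)|\,|D(ix)|},\qquad x\in\mathcal{C}_{N}.\label{doob}
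\end{equation}

\subsection{The unitary case}

Large deviations for Dyson's Brownian motion go back to Cabanal-Duvillard and Guionnet \cite{CDG}, and the full principle on the line is due to Guionnet and Zeitouni \cite{GZ}. We need a pointwise version on the cover of the circle. We prove it by combining the variational formula of Bou\'{e} and Dupuis \cite{BD} with the stability of convex gradient flows, in the manner of \cite{Attouch}.

\begin{proposition}
\label{unitary.prop}There is a continuous function $\Phi$ on $\mathcal{X}$ such that $J=2E+\Phi$ and $f_{t}(x^{N})\rightarrow\Phi(x)$ whenever $x^{N}\in\overline{\mathcal{C}}_{N}$ converges to $x$.
\end{proposition}

We state two lemmas, prove the proposition, and then return to the lemmas.

\begin{lemma}
\label{gamma.lem}The energies have the following properties.
\begin{enumerate}
\item If $x^{N}\rightarrow x$, then $\liminf E_{N}(x^{N})\geq E(x)$.
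\item For $0<\varepsilon<1$, each $x\in\overline{\mathcal{C}}_{N}$ is within $C\varepsilon$ of a point $z$ with $E_{N}(z)\leq\frac{1}{2}\log(1/\varepsilon)$. The same holds for $\mathcal{X}$ and $E$.
\item For each $x\in\mathcal{X}$, there are $x^{N}\rightarrow x$ such that $\limsup E_{N}(z^{N})\leq E(x)$ whenever $\max_{j}|z_{j}^{N}-x_{j}^{N}|\leq N^{-3}$.
\end{enumerate}
\end{lemma}

\begin{lemma}
\label{flow.lem}Suppose $h_{N}\in L^{2}([0,t];\mathbb{R}^{N})$ converges weakly to $h$ in $L^{2}([0,t];\mathcal{H})$. Let $y_{N}$ solve $\dot{y}_{N}+\partial E_{N}(y_{N})\ni h_{N}$ with $y_{N}(0)=\alpha$. Then $y_{N}(t)\rightarrow y^{h}(t)$. Similarly, $y^{h}(t)$ is sequentially continuous in $h$ for the weak topology, so $J$ is lower semicontinuous.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{unitary.prop}]
Extend $f_{t}$ to $\mathcal{X}$ by composing with the orthogonal projection onto $\mathbb{R}^{N}$. By Lemma \ref{basic.lem} and the Arzel\`{a}--Ascoli theorem, every subsequence has a further subsequence along which $f_{t}$ converges, uniformly on compact sets, to a continuous function $\Phi$. It suffices to show that $2E+\Phi=J$, since this determines $\Phi$ on a dense set.

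For a bounded Lipschitz function $F$ on $\mathcal{H}$, put
\[
\Lambda_{N}(F)=-\frac{1}{N^{2}}\log\mathbb{E}\,e^{-N^{2}F(x(t))}.
\]
We compute its limit in two ways.

First, we use (\ref{dysonDensity}). Large values of $\bar{x}$ are negligible, by (\ref{f0}). The volume of the remaining region, and that of a cube of side $N^{-3}$, are both $e^{o(N^{2})}$. Points 1 and 3 of Lemma \ref{gamma.lem} therefore give $\Lambda_{N}(F)\rightarrow\inf(F+2E+\Phi)$ along the subsequence.

Second, the formula of \cite{BD} states that, for a bounded measurable functional $\Psi$,
\[
-\log\mathbb{E}\,e^{-\Psi(\beta)}=\inf_{b}\mathbb{E}\left[\frac{1}{2}\int_{0}^{t}|b|^{2}\,dr+\Psi\left(\beta+\int_{0}^{\cdot}b\,dr\right)\right],
\]
where $b$ runs over bounded adapted processes. Taking $b=\sqrt{N}h$, we get
\[
\Lambda_{N}(F)=\inf_{h}\mathbb{E}\left[\frac{1}{2}\int_{0}^{t}\Vert h\Vert^{2}\,dr+F(x_{h}(t))\right],
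\]
where $x_{h}$ solves (\ref{dyson}) with the extra drift $h$. Let $y_{N}$ solve the same equation without the noise. Since $E_{N}$ is convex, It\^{o}'s formula gives
\[
d\Vert x_{h}-y_{N}\Vert^{2}\leq2N^{-1/2}\langle x_{h}-y_{N},d\beta\rangle+N^{-1}dr.
\]
Hence $\mathbb{E}\Vert x_{h}(t)-y_{N}(t)\Vert^{2}\leq t/N$, whatever $h$ is. Since $y_{N}$ is computed path by path from $h$, it follows that
\[
\Lambda_{N}(F)=\inf_{h}\left\{\frac{1}{2}\int_{0}^{t}\Vert h\Vert^{2}\,dr+F(y_{N}(t))\right\}+O(N^{-1/2}),
\]
where $h$ is now deterministic. By Lemma \ref{flow.lem}, this infimum converges to $\inf(F+J)$. For the lower bound, take a weak limit of nearly optimal controls. For the upper bound, project a given control onto $\mathbb{R}^{N}$.

The functions $2E+\Phi$ and $J$ are lower semicontinuous and bounded below, and they give the same infimum for every $F$. They are therefore equal.
\end{proof}

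\begin{proof}[Proof of Lemma \ref{gamma.lem}]
For Point 1, truncate the logarithm at a level $-M$. The diagonal terms then contribute $O(M/N)$. Let $N$ and then $M$ tend to infinity.

For Point 2, let $e$ be the configuration of $N$ equally spaced points with the same mean as $x$, so that $E_{N}(e)=-(\log N)/(2N)\leq0$. Put $z=(1-\varepsilon)x+\varepsilon e$. Since the sine is concave and non-negative on $[0,\pi]$, we have $\sin\frac{z_{k}-z_{j}}{2}\geq\varepsilon\sin\frac{e_{k}-e_{j}}{2}$ for $j<k$. The bound follows. For $E$, use the linear function of slope $2\pi$ in place of $e$.

For Point 3, let $x'$ be the projection of $x$ onto $\mathbb{R}^{N}$. Jensen's inequality on each off-diagonal square of side $1/N$ gives $E_{N}(x')\leq E(x)+C/N$. Put $x^{N}=(1-1/N)x'+e/N$. By convexity, $\limsup E_{N}(x^{N})\leq E(x)$. All circular gaps of $x^{N}$ are at least $2\pi/N^{2}$, so moving the coordinates by $N^{-3}$ changes $E_{N}$ by $O(1/N)$.
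\end{proof}

\begin{proof}[Proof of Lemma \ref{flow.lem}]
For $r<r'$ and any $z$ with $E_{N}(z)<\infty$, convexity gives
\begin{equation}
\tfrac{1}{2}\Vert y_{N}(r')-z\Vert^{2}-\tfrac{1}{2}\Vert y_{N}(r)-z\Vert^{2}\leq\int_{r}^{r'}\big(E_{N}(z)-E_{N}(y_{N})+\langle h_{N},y_{N}-z\rangle\big).\label{evi}
\end{equation}
The mean of $y_{N}$ has derivative $\bar{h}_{N}$, so the paths stay in a fixed compact subset of $\mathcal{X}$. Choosing $z$ near $y_{N}(r)$ as in Point 2 of Lemma \ref{gamma.lem}, we obtain
\[
\Vert y_{N}(r')-y_{N}(r)\Vert^{2}\leq C\left(\varepsilon^{2}+(r'-r)\log(2/\varepsilon)+\sqrt{r'-r}\right).
\]
Thus, the paths are equicontinuous.

By Fatou's lemma and Points 1 and 3 of Lemma \ref{gamma.lem}, any uniform limit $y$ satisfies (\ref{evi}) with $E$ and $h$ in place of $E_{N}$ and $h_{N}$. If $p\in\partial E(z)$, we may bound $E(z)-E(y)$ by $\langle p,z-y\rangle$. The resulting inequalities characterize the solution of (\ref{flow}), by \cite[Proposition 3.6]{Brezis}. Hence $y=y^{h}$. The same argument applies with $E_{N}=E$ throughout.
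\end{proof}

\subsection{Continuity of the gradient}

In this subsection, $m=-\nabla f_{t}$. The next result says that $f_{t}$ develops no corners as $N\rightarrow\infty$, even at configurations in which many angles coincide. It is for this step that we passed to the cover, since the sum over $n$ in (\ref{Gconv}) can create corners.

\begin{proposition}
\label{grad.prop}Suppose $x=x^{N}$ and $y=y^{N}$ are points of $\mathbb{R}^{N}$ such that $\bar{x}$ is bounded and $\Vert x-y\Vert\rightarrow0$ as $N\rightarrow\infty$. Then $\Vert m(x)-m(y)\Vert\rightarrow0$.
\end{proposition}

We first show that the gradient is nearly constant on each cluster of angles. Let $d_{jk}$ be the distance between $x_{j}$ and $x_{k}$ in $\mathbb{R}/2\pi\mathbb{Z}$.

\begin{lemma}
\label{cluster.lem}If $|\bar{x}|\leq R$ and $0<\eta\leq1$, then
\[
\frac{1}{N^{2}}\sum_{j,k:\;d_{jk}<\eta}|m_{j}(x)-m_{k}(x)|\leq C_{R}\,\eta.
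\]
\end{lemma}

\begin{proof}
By symmetry and continuity, we may assume $x\in\mathcal{C}_{N}$. We regard (\ref{doob}) as a function of $t$ as well as $x$. We have
\[
Z_{t}(\alpha,x)=\Gamma_{t}(x-\alpha)\;\mathbb{P}\left((1-r)\alpha+rx+\sqrt{t/N}\,b_{r}\in\mathcal{C}_{N}\text{ for }0\leq r\leq1\right),
\]
where $b$ is a standard Brownian bridge. Since $\mathcal{C}_{N}$ is convex, the probability is nonincreasing in $t$. Therefore,
\[
\frac{\partial}{\partial t}\log G_{t}\leq\frac{|\varrho|^{2}}{2N}+\frac{N|x-\alpha|^{2}}{2t^{2}}\leq C_{R}N^{2}.
\]

On the other hand, the heat equation for $Z_{t}$ gives
\[
2\frac{\partial}{\partial t}\log G_{t}=\frac{\Delta G_{t}}{NG_{t}}+\sum_{j<k}T_{jk},\qquad T_{jk}:=(m_{j}-m_{k})\cot\frac{x_{j}-x_{k}}{2},
\]
where $\Delta$ is the Euclidean Laplacian. Point 1 of Lemma \ref{basic.lem} shows that $\Delta G_{t}/G_{t}\geq\Delta\log G_{t}\geq-N^{2}/t$. Hence $\sum T_{jk}\leq C_{R}N^{2}$. Point 2 of that lemma shows that each $T_{jk}$ is at least $-2/t$, so that $\sum|T_{jk}|\leq C_{R}N^{2}$ as well. Finally, $|m_{j}-m_{k}|\leq\eta|T_{jk}|$ when $d_{jk}<\eta$.
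\end{proof}

\begin{proof}[Proof of Proposition \ref{grad.prop}]
Applying an element of $\mathcal{W}$ to both points and perturbing $x$ slightly, we may assume $x\in\mathcal{C}_{N}$. The coordinates of $m(x)$ and $m(y)$ are uniformly bounded. Pass to a subsequence along which the empirical distribution of the triples $(e^{ix_{j}},m_{j}(x),m_{j}(y))$ converges to the law of a random vector $(\zeta,M,M')$. We must show that $M=M'$ almost surely.

We claim first that $M$ is a function of $\zeta$. Let $(e^{i\phi_{1}},M_{1})$ and $(e^{i\phi_{2}},M_{2})$ lie in the support of $(\zeta,M)$, with $0\leq\phi_{1}<\phi_{2}<2\pi$. Point 2 of Lemma \ref{basic.lem} gives
\[
M_{1}+\phi_{1}/t\leq M_{2}+\phi_{2}/t.
\]
It follows that the support has more than one point above at most countably many values of $\zeta$. Among these values, only the atoms of $\zeta$ matter. If $(\tilde{\zeta},\tilde{M})$ is an independent copy of $(\zeta,M)$, Lemma \ref{cluster.lem} gives
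\[
\mathbb{E}\big[|M-\tilde{M}|;\,\zeta=\tilde{\zeta}\big]\leq C\eta\qquad\text{for every }\eta\in(0,1].
\]
Thus, $M$ is almost surely constant on each atom, and the claim follows. The pairs $(e^{iy_{j}},m_{j}(y))$ converge in distribution to $(\zeta,M')$, so the same argument shows that $M'$ is a function of $\zeta$.

Next, let $\psi$ be a smooth real function on the circle and put $\xi_{j}=\psi(e^{ix_{j}})$. For $|\varepsilon|$ small, depending only on $\psi$, the point $x+\varepsilon\xi$ lies in $\mathcal{C}_{N}$, and its circular gaps are comparable to those of $x$. Hence
\[
\frac{d^{2}}{d\varepsilon^{2}}E_{N}(x+\varepsilon\xi)=\frac{1}{N^{2}}\sum_{j<k}\frac{(\xi_{j}-\xi_{k})^{2}}{4\sin^{2}\frac{1}{2}(x_{j}-x_{k}+\varepsilon(\xi_{j}-\xi_{k}))}\leq C_{\psi}.
\]
The Dirichlet heat kernel of a convex domain is log-concave \cite[Section 6]{BL}. By (\ref{doob}), the function $f_{t}+E_{N}$ is therefore convex on $\mathcal{C}_{N}$, and so
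\[
f_{t}(x+\varepsilon\xi)\geq f_{t}(x)-\varepsilon\langle m(x),\xi\rangle-C_{\psi}\varepsilon^{2}.
\]
Point 1 of Lemma \ref{basic.lem}, applied at $y$, gives
\[
f_{t}(x+\varepsilon\xi)\leq f_{t}(y)-\langle m(y),x+\varepsilon\xi-y\rangle+\frac{\Vert x+\varepsilon\xi-y\Vert^{2}}{2t}.
\]
Since $f_{t}(y)-f_{t}(x)\rightarrow0$, these inequalities yield $\varepsilon\,\mathbb{E}[\psi(\zeta)(M'-M)]\leq C\varepsilon^{2}$ for small $\varepsilon$ of either sign. Hence $\mathbb{E}[\psi(\zeta)(M'-M)]=0$ for all $\psi$. Because $M'-M$ is a function of $\zeta$, it vanishes.
\end{proof}

\subsection{Undoing the convolution}

We now solve the equation $G_{t}=G_{s}\ast\Gamma_{\sigma}$ for $G_{s}$, on the exponential scale. The method is exponential tilting, as in the G\"{a}rtner--Ellis theorem.

\begin{proposition}
\label{deconv.prop}Uniformly for $x\in\mathbb{R}^{N}$ with $\bar{x}$ in a bounded set,
\[
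f_{s}(x)=\max_{y\in\mathbb{R}^{N}}\left\{f_{t}(y)-\frac{\Vert x-y\Vert^{2}}{2\sigma}\right\}+o(1).
\]
\end{proposition}

\begin{proof}
Recall that $\sigma<t$. By (\ref{f0}) and Lemma \ref{basic.lem}, the maximum is attained at a point $y$ with $\Vert x-y\Vert\leq C$. Consider the formula
\[
G_{t}(y)=\int G_{s}(z)\,\Gamma_{\sigma}(y-z)\,dz.
\]
We restrict the integral to the ball $\Vert z-x\Vert\leq1/N$, whose volume is $e^{o(N^{2})}$, and use the Lipschitz bound on $f_{s}$. This gives
\[
f_{t}(y)\leq f_{s}(x)+\frac{\Vert x-y\Vert^{2}}{2\sigma}+o(1).
\]

For the reverse inequality, let $Q$ be the probability measure $G_{s}(z)\Gamma_{\sigma}(y-z)\,dz/G_{t}(y)$. At the maximum, we have $\nabla f_{t}(y)=(y-x)/\sigma$. Thus, for each $\xi\in\mathbb{R}^{N}$,
\begin{equation}
\frac{1}{N^{2}}\log\int e^{N^{2}\langle\xi,z-x\rangle/\sigma}\,dQ(z)=f_{t}(y)-f_{t}(y+\xi)+\langle\nabla f_{t}(y),\xi\rangle+\frac{\Vert\xi\Vert^{2}}{2\sigma}.\label{tilt}
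\end{equation}
Fix $\eta\in(0,1)$. By Proposition \ref{grad.prop}, there is $\varepsilon>0$ such that, for all large $N$, the right-hand side of (\ref{tilt}) is at most $\varepsilon\eta/(4\sigma)$ whenever $\Vert\xi\Vert=\varepsilon$.

The sphere $\Vert\xi\Vert=\varepsilon$ has an $(\varepsilon/2)$-net with at most $5^{N}$ points. If $\Vert z-x\Vert>\eta$, some point $\xi$ of the net satisfies $\langle\xi,z-x\rangle\geq\varepsilon\eta/2$. Markov's inequality then gives, for large $N$,
\[
Q(\Vert z-x\Vert>\eta)\leq5^{N}e^{-N^{2}\varepsilon\eta/(4\sigma)}\leq\frac{1}{2}.
\]
Hence $G_{t}(y)$ is at most twice the integral of $G_{s}(z)\Gamma_{\sigma}(y-z)$ over $\Vert z-x\Vert\leq\eta$. Using the Lipschitz bound again, we get
\[
f_{t}(y)\geq f_{s}(x)+\frac{\Vert x-y\Vert^{2}}{2\sigma}-C\eta-o(1).
\]
Since $\eta$ is arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{angular.thm}]
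Suppose $x^{N}\in\overline{\mathcal{C}}_{N}$ converges to $x$. By (\ref{fold}), the maximum in Proposition \ref{deconv.prop} can be taken over $\overline{\mathcal{C}}_{N}$, and the maximizers lie in a compact subset of $\mathcal{X}$. Proposition \ref{unitary.prop} then gives
\[
f_{s}(x^{N})\rightarrow\max_{y\in\mathcal{X}}\left\{\Phi(y)-\frac{\Vert x-y\Vert^{2}}{2\sigma}\right\}=\Phi^{\sigma}(x).
\]
The last equality holds because $\Phi$ is continuous and equals $J-2E$ on the dense set where $E$ is finite. By Lemma \ref{basic.lem}, we also conclude that $f_{s}^{0}$ is bounded uniformly in $N$. Thus, $\Phi^{\sigma}$ is continuous and tends to infinity with $|\bar{x}|$, and the infimum defining $\Theta$ is attained.

Now suppose only that the empirical measures of $x^{N}\in\overline{\mathcal{C}}_{N}$ converge to $\nu$. By (\ref{f0}), the sum in (\ref{Gconv}) is dominated by the $O(N)$ terms for which the mean of $S^{n}x^{N}$ is bounded. Every limit of such points is a lift of $\nu$, and by (\ref{lifts}) every lift occurs. Hence $-N^{-2}\log g(x^{N})\rightarrow\The(\nu)$, where we recall that $g$ is symmetric and periodic in each variable.

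This convergence holds along every sequence of configurations whose empirical measures converge. Since the space of probability measures on the circle is compact, it follows that $\Theta$ is continuous and that the convergence is uniform.
\end{proof}

\section{Proof of the large deviation principle\label{proofs.sec}}

\subsection{The Coulomb gas}

Let $\mathbb{P}^{0}$ be the probability measure with density $C_{N}|D(w)|^{2}e^{-N|v|^{2}/\tau_{1}}$. By (\ref{unitaryCase}), the law of the eigenvalues is $g(\delta)\,d\mathbb{P}^{0}$.

\begin{lemma}
\label{coulomb.lem}Under $\mathbb{P}^{0}$, the measure $\mu_{N}$ satisfies a large deviation principle at speed $N^{2}$ with good rate function $I_{0}$.
\end{lemma}

\begin{proof}
This is the usual large deviation principle for a Coulomb gas \cite{BZ,HP}, here on a cylinder. We recall why it applies. For points $w=v+i\theta$ and $w'=v'+i\theta'$ of the cylinder, put
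\[
K(w,w')=-\log\left|2\sinh\frac{w-w'}{2}\right|+\frac{v^{2}+v'^{2}}{2\tau_{1}}.
\]
Then $I_{0}(\mu)=\iint K\,d\mu\,d\mu+\tau_{1}/12$. The density of $\mathbb{P}^{0}$ is
\[
C_{N}\exp\Big\{-\sum_{j\neq k}K(w_{j},w_{k})\Big\}\,e^{-|v|^{2}/\tau_{1}},\qquad\frac{\log C_{N}}{N^{2}}\rightarrow-\frac{\tau_{1}}{12}.
\]
The bound $K\geq(v^{2}+v'^{2})/(4\tau_{1})-C$ gives exponential tightness and compact level sets. Replacing $K$ by the bounded continuous function $\min(K,M)$ and letting $M\rightarrow\infty$ gives the upper bound.

If $\mu$ has a bounded density with compact support, Jensen's inequality with respect to $\mu^{\otimes N}$, conditioned on $\mu_{N}$ being near $\mu$, gives the lower bound at $\mu$. A general $\mu$ with $I_{0}(\mu)<\infty$ is approximated by first conditioning on a large compact set and then convolving with a narrow bump function. The convolution does not increase the logarithmic term, because that term is convex and translation invariant.
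\end{proof}

\begin{proof}[Proof of Theorem \ref{ldp.thm}]
By Theorem \ref{angular.thm}, the density of the eigenvalues with respect to $\mathbb{P}^{0}$ is
\[
\exp\{-N^{2}\Theta(\delta_{\ast}\mu_{N})+o(N^{2})\},
\]
with a uniform error. The function $\mu\mapsto\Theta(\delta_{\ast}\mu)$ is bounded and continuous. Lemma \ref{coulomb.lem} and Varadhan's lemma \cite[Section 4.3]{DZ} give the large deviation principle with rate function $I_{0}(\mu)+\Theta(\delta_{\ast}\mu)$. No constant needs to be subtracted, since the tilted measure already has total mass $1$.
\end{proof}

\subsection{The zero of the rate function}

For $x\in\mathcal{X}$, define
\begin{equation}
E^{\sigma}(x)=\min_{y\in\mathcal{X}}\left\{2E(y)+\frac{\Vert x-y\Vert^{2}}{2\sigma}\right\}.\label{prox}
\end{equation}
The next lemma comes from the identity behind Theorem \ref{coupling.thm}.

\begin{lemma}
\label{prox.lem}If $x$ is a lift of $\delta_{\ast}\mu$, then $I_{0}(\mu)\geq E^{\sigma}(x)$.
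\end{lemma}

\begin{proof}
Under $\mathbb{P}^{0}$, the density of $\delta$ is the right-hand side of (\ref{marginal}). We evaluate it at $x^{N}\in\overline{\mathcal{C}}_{N}$. Split off the factor $e^{-|x^{N}-\phi|^{2}/(2\sigma)}$ from the Gaussian, and bound the rest of the integrand by its supremum. By (\ref{fold}), the density is at most
\[
\exp\left\{-N^{2}\inf_{y\in\mathcal{C}_{N}}\left[2E_{N}(y)+\left(1-\frac{1}{N}\right)\frac{\Vert x^{N}-y\Vert^{2}}{2\sigma}\right]+o(N^{2})\right\}.
\]
If $x^{N}\rightarrow x$, compactness and Point 1 of Lemma \ref{gamma.lem} show that the lower limit of the infimum is at least $E^{\sigma}(x)$. By (\ref{lifts}), this applies to any configurations whose empirical measures converge to $\delta_{\ast}\mu$. Thus, for each $\varepsilon>0$, there is a neighborhood $O$ of $\delta_{\ast}\mu$ such that
\[
\mathbb{P}^{0}(\delta_{\ast}\mu_{N}\in O)\leq e^{-N^{2}(E^{\sigma}(x)-\varepsilon)}
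\]
for large $N$. The lower bound in Lemma \ref{coulomb.lem} now gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{zero.thm}]
A good rate function has at least one zero. Suppose $I(\mu)=0$. Choose a lift $x$ of $\delta_{\ast}\mu$ with $\Phi^{\sigma}(x)=\Theta(\delta_{\ast}\mu)$, and let $y$ be the minimizer in (\ref{prox}). By Lemma \ref{prox.lem} and (\ref{PhiSigma}),
\[
0=I(\mu)\geq E^{\sigma}(x)+\Phi^{\sigma}(x)\geq J(y).
\]
Since $\Vert y^{h}(t)-y^{0}(t)\Vert\leq\int_{0}^{t}\Vert h\Vert\,dr$, it follows that $y=y^{0}(t)$. The minimizing property of $y$ says that
\[
x\in y+2\sigma\,\partial E(y).
\]

We check that $\partial E(y)$ has only one element. Since $E(y)<\infty$, the function $e^{iy}$ is injective off a null set. The functions $\psi(e^{iy})$, with $\psi$ smooth, are therefore dense in $\mathcal{H}$. For each such $\psi$, the function $\varepsilon\mapsto E(y+\varepsilon\psi(e^{iy}))$ is finite near $0$ and differentiable at $0$. Its derivative determines the inner product of any subgradient with $\psi(e^{iy})$. Thus, the subgradient is unique.

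We conclude that all zeros of $I$ have the same twisted-angle law $\nu$, which has the lift stated in the theorem. On the convex set of measures with $\delta_{\ast}\mu=\nu$, the function $I$ differs from $I_{0}$ by a constant. Since the logarithmic energy is strictly convex where $I_{0}$ is finite, $I$ has only one zero $\mu_{\ast}$.

The large deviation upper bound now gives the estimate $e^{-cN^{2}}$ outside each neighborhood of $\mu_{\ast}$. In particular, $\mu_{N}\rightarrow\mu_{\ast}$ almost surely. Finally, \cite[Theorem 1.1]{BCKP} states that if invertible initial matrices converge in $\ast$-distribution to $u$, then $\mu_{N}$ converges almost surely to the Brown measure of $ub_{t,\gamma}$. Hence $\mu_{\ast}$ is this Brown measure.
\end{proof}

\end{document}
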